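# Phase diagram of the random-phase kicked rotor at strong anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional kicked pseudo-rotor with random phases, which underlies the theory of cold-atom experiments on the Anderson transition. Let $k$ be the kick strength in units of the reduced Planck constant, and $\varepsilon$ the anisotropy parameter. We prove exponential localization at all times when $\varepsilon k^2$ is below an absolute constant. When $\varepsilon k^2$ exceeds a power of $\log k$, we prove diffusion with the classical diffusion tensor up to a time horizon that grows as a stretched exponential, and complete delocalization of the Floquet states on large tori. On these scales the boundary is $k\sim\varepsilon^{-1/2}$ up to logarithms, rather than the $\varepsilon^{-2/3}$ obtained from the self-consistent theory.

## 1. Introduction

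Interference can stop a wave from spreading through a disordered medium [1]. In three dimensions it does so only for strong enough disorder, and the threshold depends on microscopic details such as anisotropy. The quasiperiodic kicked rotor [2] has made this threshold accessible to cold-atom experiments [3].

Lopez *et al* [4] measured the critical kick strength $K_c$ as a function of the modulation amplitude $\varepsilon$. Treating the phases of the rotor as random and applying the self-consistent theory of localization, they predicted $K_c\propto\varepsilon^{-2/3}$ at small $\varepsilon$. That theory depends on a cutoff. With a different cutoff, Yamada and Ikeda [5] obtained $\varepsilon_c\propto K^{-2}$ and supported it numerically, in line with older arguments for weakly coupled chains [6]. The exponent $1/2$ found below is therefore theirs. To our knowledge, neither side of this law had been proved.

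Localization is known rigorously for unitary Anderson models with finite-range hopping in one dimension, at strong disorder and at band edges [7]. For the unmodulated rotor see [8, 9]. Delocalization on long finite scales has been proved for random band matrices [10] and for the Anderson model [11]. Two recent preprints treat the isotropic Anderson model in infinite volume, in dimensions $d\ge3$ [12] and $d=2$ [13], and further developments appear in [14]. These works do not locate the boundary as a function of anisotropy.

Here we approach the boundary from both sides, in the random-phase model used in [4] and with no further approximation. Theorem 1 gives localization for $\varepsilon k^2\le c$, and Theorem 2 gives diffusion once $\varepsilon k^2$ is logarithmically large.

We borrow several tools. Averaging over one scattering port at a time, and reading squared amplitudes as conductances, are central to [12, 13]. The insulating side follows the fractional-moment method [15–17]. The diffusive side adapts the matrix martingale that Kyng and Sachdeva [18] introduced for randomized Gaussian elimination. What we add is a localization criterion that loses no power of $k$, and an estimate of the individual amplitudes that closes the martingale argument using only one return sum of the classical walk.

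## 2. Disorder and anisotropy in the random-phase rotor

The evolution over one period on $\ell^2(\mathbb Z^3)$ is $U=JV_0$. Here $V_0=\mathrm{diag}(e^{-i\phi_a})$ has independent uniform phases. The kick $J$ acts in the conjugate variable $x$ as multiplication by $e^{-ikW(x)}$, where
$$W(x)=\cos x_1\,(1+\varepsilon\cos x_2\cos x_3).$$
We assume $k\ge1$ and $0<\varepsilon\le1/2$, and write $g=\varepsilon k^2$. The letters $c,C$ denote positive absolute constants, and $\mathbb E$ is the average over phases.

Since $W$ is even, $J$ is symmetric. The numbers $T_{ab}=T(a-b)=|J_{ab}|^2$ define a classical random walk. By Parseval's identity $\sum_a a_j^2T(a)=2D_{jj}$, with
$$D_{11}=\frac{k^2}{4}\Big(1+\frac{\varepsilon^2}{4}\Big),\qquad D_{22}=D_{33}=\frac{\varepsilon^2k^2}{16}.$$

For an observation time $\tau\ge2$, put $\eta=1/\tau$ and $r^2=1-\eta$. The time-averaged momentum distribution and its second moments are
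$$\Pi_\tau(a)=\eta\sum_{t\ge1}r^{2(t-1)}\,\mathbb E|(U^t)_{a0}|^2,\qquad \langle p_j^2\rangle_\tau=\sum_a a_j^2\,\Pi_\tau(a).$$
The classical walk would give exactly $2D_{jj}\tau$ for the latter.

We introduce the disorder one site at a time. A site $a$ is *open* if $v_a=0$ and *closed* if $v_a=re^{-i\phi_a}$. Set
$$V=\mathrm{diag}(v_a),\qquad G=(J^{-1}-V)^{-1}=G^{\mathsf T},\qquad P_{ab}=|G_{ab}|^2 .$$
When all sites are open, $G=J$. When all are closed, the Neumann series and an average over a common rotation of the phases give $\Pi_\tau(a)=\eta\,\mathbb EP_{a0}$.

Let $\rho=1-V^*V$. Taking norms in $J^{-1}Gy=VGy+y$ gives $G^*\rho G=1+VG+G^*V^*$. Hence $\rho^{1/2}G\rho^{1/2}-V^*$ is an isometry, and
$$\sum_b\rho_bP_{ab}=\kappa_a:=1+2\,\mathrm{Re}(v_aG_{aa}),\qquad \|\rho^{1/2}G\rho^{1/2}\|\le2. \tag{1}$$
It also follows that the block $G_{OO}$ on the set $O$ of open sites is a contraction.

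Closing one site $j$ changes $G$ into
$$G'_{ab}=G_{ab}+wG_{aj}G_{jb},\qquad w=\frac{v_j}{1-v_jG_{jj}}. \tag{2}$$
On averaging over $\phi_j$,
$$\mathbb Ew=0,\qquad \sigma:=\mathbb E|w|^2=\frac{r^2}{1-r^2P_{jj}},\qquad \sigma\sum_{a\in O\setminus j}P_{aj}\le1, \tag{3}$$
where the inequality uses (1). Therefore
$$P'_{ab}=P_{ab}+\sigma P_{aj}P_{jb}+Y_{ab},\qquad \mathbb EY=0, \tag{4}$$
with
$$Y_{ab}=2\,\mathrm{Re}\big(w\,\overline{G_{ab}}\,G_{aj}G_{jb}\big)+(|w|^2-\sigma)P_{aj}P_{jb}.$$
The term with $\sigma$ is the classical elimination of a node from a resistor network. All interference is contained in $Y$.

## 3. The insulating side of the anisotropy phase diagram

**Four averaging rules.** Close a finite set $F\subset O$, turning $G$ into $G'$, and average over its phases only. Let $y$ be a fixed vector, $Q\subset O\setminus F$, and $M$ a fixed matrix. For a finitely supported real $f$, let $\mathcal C(f)=\frac12\sum_{a,b\in O}P_{ab}(f_a-f_b)^2$. Then

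- (a) $\|(Gy)_Q\|^{1/2}\le\mathbb E\|(G'y)_Q\|^{1/2}$;
- (b) $\mathbb E\|(G'y)_Q\|^2\le\|(Gy)_{Q\cup F}\|^2$;
- (c) $\mathbb E\|MV_F(G'y)_F\|^{1/2}\le C\|M\|_{\rm HS}^{1/2}\|(Gy)_F\|^{1/2}$;
- (d) $\mathbb E\,\mathcal C'(f)\le\mathcal C(f)$.

Rule (a) is subharmonicity in the variables $v_a$, $a\in F$.

For (b), close the sites one at a time. By (2) and (3), the amplitude lost at $j$ pays for the mean gain of squared norm on any set of remaining open sites.

For (c), a form of the estimate in [16, 13], write $(G'y)_F=(1-G_{FF}V_F)^{-1}(Gy)_F$ and replace $V_F$ by $zV_F$, with $z$ uniform on the unit circle. For a strict contraction $A$, the function $h(z)=\langle u,(1-zA)^{-1}u\rangle$ has nonnegative real part. Thus $|h|^{1/2}\le\sqrt2\,\mathrm{Re}\,h^{1/2}$, whose mean is $\sqrt2\|u\|$. Polarization gives
$$\mathbb E_z|\langle u',(1-zA)^{-1}u\rangle|^{1/2}\le C\|u'\|^{1/2}\|u\|^{1/2}.$$
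Take $u'=(MV_F)^*\zeta$ and average over a standard complex Gaussian vector $\zeta$. This gives (c), with a constant independent of $|F|$.

Rule (d) is the single-port comparison of [13]. With $t_a=P_{aj}$, equations (3) and (4) show that closing $j$ changes the mean of $\mathcal C(f)$ by
$$\frac\sigma2\sum_{a,b\in O\setminus j}t_at_b(f_a-f_b)^2-\sum_{a\in O\setminus j}t_a(f_a-f_j)^2\le0 .$$

**Transmission out of one block.** Let $A_0$ be a large constant, and assume $g\le1/A_0$. Cut the lattice into blocks of $L\times1\times1$ sites, with $L=\lceil A_0k^2\rceil$. Then
$$\theta:=\frac{k^2}{L}+L\varepsilon^2k^2\le\frac3{A_0}.$$
Let $d(Q,Q')$ be the $\ell^1$ distance between block labels.

Fix a block $Q$. Let $B=B_+\cup B_-$ be the union of its two neighbours along direction 1, and let $G^B$ be the matrix with only $B$ closed. We claim that every block $Q'$ outside $Q\cup B$ satisfies
$$\theta_{Q'}:=\mathbb E\|G^B_{QQ'}\|_{\rm HS}^2\le C\theta\,e^{-d(Q,Q')}. \tag{5}$$

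Take $f=1$ on $Q$, decreasing linearly across $B_\pm$, and zero elsewhere. A step $u$ along direction 1 has $\|f(\cdot+u)-f\|^2\le2u_1^2/L$. Any other step has $\|f(\cdot+u)-f\|^2\le6L$, and such steps have total probability at most $2D_{22}+2D_{33}$. Rule (d) gives $\sum_{Q'}\theta_{Q'}\le C\theta$, which proves (5) for $d\le2$.

For $d\ge3$, rule (b) gives $\theta_{Q'}\le\sum_{a\in Q\cup B,\,b\in Q'}T_{ab}$. Each step $u$ in this sum has
$$\nu(u):=|u_1|/L+|u_2|+|u_3|\ge d-2.$$
On the contours $|\mathrm{Im}\,x_1|=1/(2L)$, $|\mathrm{Im}\,x_2|=|\mathrm{Im}\,x_3|=1/2$, we have $|\mathrm{Im}\,kW|\le C(k/L+\varepsilon k)\le C$. Parseval's identity for $\partial_je^{-ikW}$ on these contours gives $\sum_uT(u)u_j^2e^{\nu(u)}\le CD_{jj}$. Hence
$$\theta_{Q'}\le3L\,e^{2-d}\sum_uT(u)\nu(u)^2e^{\nu(u)}\le C\theta e^{-d},$$
and (5) follows.

**Iteration.** Let $Q_0$ be the block containing the origin. Define
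$$\Phi(Q)=\mathbb E\|(Ge_0)_Q\|^{1/2}\le1,$$
where the open set is exactly $Q\cup\{0\}$. Suppose $0\notin Q\cup B$. The resolvent identity reads
$$(Ge_0)_Q=(G^Be_0)_Q+\sum_{Q'}G^B_{QQ'}V_{Q'}(Ge_0)_{Q'},$$
where the origin is omitted from $Q_0$ in the sum.

Let $G^{(1)}$ be obtained from $G$ by opening $Q'$, and $G^{(2)}$ by opening both $Q'$ and $B$. We average the square root of the norm of the term $Q'$ in three stages.

1. Over the phases of $Q'$, rule (c) bounds it by $C\|G^B_{QQ'}\|_{\rm HS}^{1/2}\|(G^{(1)}e_0)_{Q'}\|^{1/2}$.
2. Over the phases of $B$, Hölder's inequality and rule (b) bound this by $C\theta_{Q'}^{1/4}\|(G^{(2)}e_0)_{Q'\cup B}\|^{1/2}$.
3. Over the remaining phases, we split the last norm among its three blocks and apply rule (a) to each.

The outcome is
$$\Phi(Q)\le\theta_{Q_0}^{1/4}+C\sum_{Q'}\theta_{Q'}^{1/4}\big[\Phi(Q')+\Phi(B_+)+\Phi(B_-)\big].$$
Let $m_R=\sup_Q e^{\min(d(Q,Q_0),R)/8}\,\Phi(Q)$, which is finite. By (5),
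$$m_R\le\max\{e^{1/8},\;C\theta^{1/4}(1+m_R)\}.$$
For $A_0$ large this forces $m_R\le2$. Letting $R\to\infty$ gives $\Phi(Q)\le2e^{-d(Q,Q_0)/8}$, uniformly in $\tau$.

**Return to the dynamics.** We proceed in the spirit of [17]. Let $\tilde G$ have only the origin open. By rule (c), $\mathbb E|\tilde G_{a0}|^{1/2}\le C\Phi(Q)$ for $a\in Q\setminus\{0\}$. Closing the origin gives $G_{a0}=\tilde G_{a0}/(1-v_0\tilde G_{00})$. For $a\ne0$ we therefore have
$$\mathbb E_{\phi_0}\,\eta P_{a0}=\frac{\eta|\tilde G_{a0}|^2}{1-r^2|\tilde G_{00}|^2}\le\min\big(1,|\tilde G_{a0}|^2\big)\le|\tilde G_{a0}|^{1/2}.$$
The bound by 1 comes from (1). We have obtained the first half of the phase diagram.

**Theorem 1.** *If $\varepsilon k^2\le c$, then for every $\tau\ge2$,*
$$\Pi_\tau(a)\le C\exp\!\big[-c\,(|a_1|/k^2+|a_2|+|a_3|)\big].$$
*In particular $\sup_\tau\langle p_1^2\rangle_\tau\le Ck^4\log^2(2k)$, and $U$ almost surely has pure point spectrum.*

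The moment bound follows by splitting the sum at $|a_1|=Ck^2\log(2k)$ and using $\sum_a\Pi_\tau(a)=1$. For the last assertion, the distributions $\Pi_\tau$ are tight, so by Wiener's theorem $e_0$ almost surely has no continuous spectral component. By translation invariance the same holds for every $e_a$.

## 4. The diffusive side of the anisotropy phase diagram

We now work on the torus $(\mathbb Z/n\mathbb Z)^3$, with $n$ odd, $N=n^3$ and $\ell=\log N$. The variable $x$ is restricted to the corresponding grid. The small parameter is
$$\gamma_0=\frac1{\varepsilon k^2}+k^{-1/3}.$$

**The classical walk.** We first show that, for small $\gamma_0$ and $n\ge k^4$,
$$\max_aT(a)\le C\gamma_0,\qquad \Gamma:=\frac1N\sum_{q\ne0}\frac{\hat T(q)^2}{1-\hat T(q)}\le C\gamma_0 . \tag{6}$$
The symbol $\hat T(q)$ is the grid average of $e^{ik[W(x+q)-W(x)]}$. This function is bounded by $C$ in a complex strip of width $1/k$, so the grid average differs from the integral by at most $Ce^{-n/k}$.

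Let $\alpha$ and $\alpha'$ be the values of $1+\varepsilon\cos x_2\cos x_3$ at $x$ and at $x+q$. Integration over $x_1$ gives the average over $(x_2,x_3)$ of the Bessel function $\mathcal J_0(ky)$, where
$$y^2=(\alpha'-\alpha)^2+4\alpha\alpha'\sin^2(q_1/2)\ge(\alpha'-\alpha)^2+q_1^2/\pi^2$$
for $|q_1|\le\pi$. The mean of $(\alpha'-\alpha)^2$ is $\varepsilon^2s/2$, with $s=1-\cos q_2\cos q_3$.

Put $\beta=\min(1,\varepsilon k)\ge1/k$. Using $1-\mathcal J_0(u)\ge c\min(1,u^2)$, $\mathcal J_0(u)^2\le C/u$ and $|\alpha'-\alpha|\le2\varepsilon$, we obtain
$$1-\hat T\ge c\big[\min(1,k^2q_1^2)+\beta^2s\big],\qquad \hat T^2\le C\min\big(1,(k|q_1|)^{-1}\big).$$
The grid error is negligible here, because the first bracket is at least $cn^{-3}$ for $q\neq0$.

The modes with $k|q_1|>1$ contribute at most $C\log(2k)/k$ to $\Gamma$, and those with $q_2=q_3=0$ contribute at most $C/n$. For the others we use
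$$\frac1n\sum_{q_1}\frac1{k^2q_1^2+\beta^2s}\le\frac1{n\beta^2s}+\frac{C}{k\beta\sqrt s}.$$
The function $s$ vanishes quadratically at $(0,0)$ and at $(\pi,\pi)$, and the second point is off the grid. The grid averages of $s^{-1}$ and $s^{-1/2}$ are thus at most $C\log n$ and $C$. Altogether $\Gamma\le C(1/g+\log(2k)/k)$. Also $\max_a T(a)^2\le N^{-1}\sum_q\hat T^2\le C\log(2k)/k$. This proves (6).

From now on we use only a number $\gamma$ such that
$$\max\Big(\max_aT(a),\ \Gamma,\ \frac1{N\eta}\Big)\le\gamma\le c\,\ell^{-19}. \tag{7}$$
Set $H=(1-r^2T)^{-1}$ and $\Theta=TH$. By Fourier transformation, the positive semidefinite matrix $T^2H$ has entries at most $3\gamma$ in modulus. Since $H=1+r^2T+r^4T^2H$ and $\Theta=T+r^2T^2H$,
$$\|\xi\|_H^2:=\langle\xi,H\xi\rangle\le2\|\xi\|_2^2+3\gamma\|\xi\|_1^2,\qquad 0\le\Theta_{ab}\le4\gamma. \tag{8}$$

**The network.** Close the sites in a uniformly random order $j_1,\dots,j_N$, independent of the phases. Let $O_i$ be the open set after $i$ steps.

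Every site $a$ carries a *detector* vertex $a^*$ of weight $\omega=\eta$. An open site also carries a *port* vertex $a$ of weight $\omega=r^2$. The total weight at $a$ is thus $\rho_a$. A matrix entry indexed by vertices means the entry for the underlying sites. After $i$ steps, define
$$\mathcal E_i(f)=\frac12\sum_{x,y}\omega_x\omega_yP_{xy}(f_x-f_y)^2,$$
where the sum runs over the vertices then present.

By (1), the edges joining the port $j$ to other vertices have total conductance $r^2(1-r^2P_{jj})$. Minimizing over $f_j$ therefore replaces $P_{xy}$ by $P_{xy}+\sigma P_{xj}P_{jy}$. Comparing with (4),
$$\mathcal E_i=\min_{f_{j_i}}\mathcal E_{i-1}+X_i,\qquad X_i(f)=\frac12\sum_{x,y}\omega_x\omega_yY_{xy}(f_x-f_y)^2 .$$
The form $X_i$ does not involve the ports already removed. By induction, $\mathcal E_i$ is the minimum over the removed ports of the martingale
$$\tilde{\mathcal E}_i=\mathcal E_0+X_1+\dots+X_i . \tag{9}$$

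We shall show that, with probability at least $1-N^{-5}$, for all $i$,
$$\max_{a,b}P_{ab}\le\mu,\qquad (1-\delta)\mathcal E_0\le\tilde{\mathcal E}_i\le(1+\delta)\mathcal E_0. \tag{10}$$
Here $\mu=C_1\gamma\ell^3$ and $\delta=C_2\mu^{1/4}\ell$, with $C_1,C_2$ large constants. Both $\mu$ and $\delta$ are small by (7).

The bounds (10) hold at $i=0$. We stop the process at the first step where they fail. Every step taken then starts from a state obeying (10), so that $|w|\le2$, $\sigma\le2$ and $\kappa_a\le3/2$. The constants $C$ below do not depend on $C_1$ or $C_2$.

Our concentration tool is the matrix Freedman inequality [19]. Let $M_i$ be a martingale of real symmetric $d\times d$ matrices, with $M_0=0$ and increments of norm at most $b$. Let $S_i$ be the sum of the conditional means of the squared increments. Then
$$\mathbb P\big(\exists i:\ \|M_i\|\ge u,\ \|S_i\|\le\varsigma^2\big)\le2d\exp\!\Big(-\frac{u^2}{2\varsigma^2+2bu/3}\Big). \tag{11}$$
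For $d\le2N$ and $u=C(\varsigma\sqrt\ell+b\ell)$, the right side is at most $N^{-8}$. By symmetric dilation, (11) also applies to vector martingales, with $S_i$ the sum of the conditional mean squared norms.

**Fluctuations of the network.** Consider the step that closes $j$, and let sums run over the remaining vertices. Equations (1) and (4) give $\sum_y\omega_yY_{xy}=\kappa'_x-\kappa_x$. Hence
$$X(f)=\sum_x\omega_x(\kappa'_x-\kappa_x)f_x^2-\sum_{x,y}\omega_x\omega_yY_{xy}f_xf_y .$$
By (2), $|\kappa'_x-\kappa_x|\le CP_{xj}$ for $x\neq j^*$, while $|\kappa'_j-\kappa_j|\le C\sqrt\mu$. The norm bound in (1) and the Cauchy–Schwarz inequality bound the double sum by $C\sum_x\omega_xP_{xj}f_x^2$. Since $X$ is unchanged by adding a constant to $f$,
$$|X(f)|\le CB_j(f),\qquad B_j(f)=\min_{u}\sum_x\omega_x\big(P_{xj}+\sqrt\mu\,\mathbf 1_{x=j^*}\big)(f_x-u)^2. \tag{12}$$

The quadratic forms $B_j$ satisfy
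$$B_j\le C\sqrt\mu\;\mathcal E_0,\qquad \sum_{j\text{ open}}B_j\le C\mathcal E_0 . \tag{13}$$

For the first bound, put $\bar f_a=\eta f_{a^*}+r^2f_a$ and shift $f$ so that $\bar f$ has mean zero. On the initial vertex set,
$$\mathcal E_0(f)=\sum_x\omega_x(f_x-\bar f_x)^2+\langle\bar f,(1-T)\bar f\rangle .$$
Split $f=(f-\bar f)+(1-T)\bar f+T\bar f$. The first two pieces have $\omega$-weighted squared norm at most $2\mathcal E_0(f)$. The third has $\|T\bar f\|_\infty^2\le\Gamma\mathcal E_0(f)$, by Cauchy–Schwarz in Fourier space. The weights in (12) are at most $2\sqrt\mu\,\omega_x$ and have total mass at most 2. Taking $u=0$ gives the bound.

For the second bound take $u=f_j$. The terms with $P_{xj}$ sum to at most $4\mathcal E(f)$, where $\mathcal E$ is the current form. For the extra term, (1) with $\kappa_j=1$ gives
$$\eta(f_{j^*}-f_j)^2\le2\eta\sum_x\omega_xP_{xj}\big[(f_{j^*}-f_x)^2+(f_x-f_j)^2\big],$$
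with $x$ running over all current vertices. Summed over $j$, this is at most $C\mathcal E(f)$. Finally $\mathcal E\le\tilde{\mathcal E}\le2\mathcal E_0$.

On the orthogonal complement of the constants, write $\hat X=\mathcal E_0^{-1/2}X\mathcal E_0^{-1/2}$, and likewise $\hat B_j$. By (12), $\hat X=\hat B_j^{1/2}Z\hat B_j^{1/2}$ with $\|Z\|\le C$. Then (13) gives
$$\|\hat X\|\le C\sqrt\mu,\qquad \hat X^2\le C\sqrt\mu\,\hat B_j .$$
The site $j_i$ is uniform in $O_{i-1}$, and $\sum_i|O_{i-1}|^{-1}\le2\ell$. So the total conditional variance is at most $C\sqrt\mu\,\ell$. Inequality (11) gives $\|\sum\hat X_i\|\le C\mu^{1/4}\ell\le\delta/2$ for $C_2$ large, up to and including the stopping step.

**Fluctuations of a row.** To control $P$, we need a bound on its rows that improves on the assumed bound $\mu$. Fix a site $a$. After step $i$, let
$$t_i=(P_{ab})_{b\in O_i},\qquad \Delta_i=r^{-2}-P_{O_iO_i}>0,\qquad \xi_i=(Y_{ab})_{b\in O_i}.$$
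Extend the increments by zero, and set
$$\tilde t_i=t_0+\sum_{m\le i}\xi_m,\qquad \tilde\Delta_i=\Delta_0-\sum_{m\le i}Y^{(m)}_{O_mO_m},$$
where $Y^{(m)}$ is the matrix $Y$ of step $m$. The matrix $r^4\tilde\Delta_i$ is the restriction of $\tilde{\mathcal E}_i$ to functions vanishing on the detectors. Hence $\tilde\Delta_i\ge(1-\delta)\Delta_0$ before stopping, and $\Delta_0^{-1}=r^2H$.

Maximize $2\langle\tilde t_i,f\rangle-\langle f,\tilde\Delta_if\rangle$ successively over $f_{j_1},\dots,f_{j_i}$. The pivot at each step is $1/\sigma$, and each maximization produces the classical term of (4). We get
$$\langle\tilde t_i,\tilde\Delta_i^{-1}\tilde t_i\rangle=Z_a(i)+\langle t_i,\Delta_i^{-1}t_i\rangle,\qquad Z_a(i)=\sum_{m\le i}\sigma_mP_{aj_m}^2,$$
where each summand is evaluated just before step $m$. Before stopping, therefore,
$$Z_a(i)\le2\|\tilde t_i\|_H^2 . \tag{14}$$

We now estimate the martingale $\tilde t_i$. Initially $\|t_0\|_H^2=(T^2H)_{aa}\le3\gamma$. In the step that closes $j$,
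$$|\xi_b|\le C|G_{aj}G_{ab}G_{jb}|+CP_{aj}P_{jb}.$$
By (1) and Cauchy–Schwarz, $\|\xi\|_1\le C|G_{aj}|$. Then (8) gives
$$\|\xi\|_H^2\le CP_{aj}\Big(\gamma+\mu^2+\sum_{b\in O}P_{jb}P_{ba}\Big)\le C\mu^2 . \tag{15}$$
The sum of the middle expression over $j\in O$ is at most $C(\gamma+\mu^2+\langle t,P_{OO}\,t\rangle)$.

The spectral bound in (10) controls the last term. The Schur complement of $\Delta_0$ on $O$ is $r^{-2}-\bar P$, where $\bar P$ sums the classical paths that avoid $O$ at intermediate times. Thus $0\le\bar P_{bb'}\le\Theta_{bb'}\le4\gamma$. The Schur complement of $\tilde\Delta$ on $O$ is $r^{-2}-P_{OO}$. Schur complements preserve the order of positive forms, so $P_{OO}\le2\delta+(1-\delta)\bar P$ as forms. Therefore
$$\langle t,P_{OO}\,t\rangle\le2\delta\|t\|_2^2+4\gamma\|t\|_1^2\le C(\delta\mu+\gamma).$$

Since $\mu\le\delta$, the total conditional variance of $\tilde t_i$ is at most $C\ell(\gamma+\delta\mu)$. Inequality (11), together with (14) and (15), gives
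$$Z_a\le C\ell^2(\gamma+\delta\mu). \tag{16}$$
This includes the stopping step, which adds at most $2\mu^2$.

**Fluctuations of the amplitudes.** Reveal $j_i$ before its phase. By (2), $G_{ab}$ is then a martingale with increments at most $2\mu$. Its total conditional variance is
$$\sum_m\sigma_mP_{aj_m}P_{bj_m}\le\tfrac12(Z_a+Z_b).$$
Inequality (11) and the bound (16) give
$$P_{ab}\le C\ell^3(\gamma+\delta\mu).$$
Choose $C_1\ge4C$. Since $\ell^3\delta$ is a constant multiple of $(\gamma\ell^{19})^{1/4}$, we can then take $c$ in (7) so small that $P_{ab}\le\mu/2$.

We have applied (11) at most $N^2+N+1$ times. Outside an event of probability $N^{-5}$, both bounds in (10) still hold at the stopping step. The process therefore never stops, and (10) is proved.

**Transport.** After the last step only the detectors remain, and
$$\mathcal E_N(f)=\frac{\eta^2}2\sum_{a,b}P_{ab}(f_{a^*}-f_{b^*})^2.$$
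Minimizing $\mathcal E_0$ over all ports gives the same expression with $\Theta$ in place of $P$. Call it $\mathcal E_{\rm cl}$.

Minimizing (10) over the ports gives $\mathcal E_N\ge(1-\delta)\mathcal E_{\rm cl}$ on the good event, and $\mathcal E_N\geq0$ always. Inserting the classical minimizer in (9) gives $\mathbb E\,\mathcal E_N\le\mathcal E_{\rm cl}$, with no assumption on the parameters. Apply both bounds to $\cos(q\cdot a)$ and $\sin(q\cdot a)$, and add. By translation invariance, on the torus,
$$(1-\delta-N^{-5})\,\frac{1-\hat T(q)}{1-r^2\hat T(q)}\;\le\;1-\hat\Pi_\tau(q)\;\le\;\frac{1-\hat T(q)}{1-r^2\hat T(q)} . \tag{17}$$

It remains to pass to $\mathbb Z^3$. Shifting the contours by $1/k$ gives $\|e^{|a|_1/k}U^te_0\|\le8C^t$. Hence the fourth moment of $\Pi_\tau$ is at most $C(k\tau)^4$, and the same is true for the classical walk.

Take $n\ge(k\tau)^4$, and use the same phases on the torus as on a fundamental cell of the lattice. For $t\le cn/k$, the weighted bound and Duhamel's formula show that the two evolutions differ by at most $Ce^{-cn/k}$. Later times have total weight at most $Ce^{-cn/(k\tau)}$. So the two characteristic functions agree to within $Ce^{-c\sqrt n}$.

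Now set $q=2\pi e_j/n$ in (17) and multiply by $2/|q|^2$. The middle term becomes $\langle p_j^2\rangle_\tau$ and the right side becomes $2D_{jj}\tau$, each up to $O((k\tau)^4/n^2)$. Letting $n\to\infty$ gives the upper bound in (18) below. For the lower bound take $n$ of order $(k\tau)^4$ and $\gamma=C\gamma_0$. The relative error is then $O(k^{-2})$, because $D_{jj}\ge1/(16k^2)$.

**Floquet states.** Let $U\psi=\lambda\psi$ on the torus, with $\|\psi\|=1$. Take $\gamma=c\ell^{-19}$ and $\eta=1/(N\gamma)$. For $|z|=1$, replacing $V_0$ by $zV_0$ preserves the law of the phases and gives $G=(1-rzU)^{-1}J$. By (1) and (10),
$$\frac{\eta\,|\psi_a|^2}{|1-rz\lambda|^2}\le\eta\sum_bP_{ab}\le\frac32 .$$
Apply this on an $\eta$-net of at most $CN$ values of $z$. One of them has $|1-rz\lambda|\le2\eta$, so $|\psi_a|^2\le6\eta$. This completes the second half of the phase diagram.

**Theorem 2.** *Let $\gamma_0=(\varepsilon k^2)^{-1}+k^{-1/3}$.*

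*(i) On $\mathbb Z^3$, if $\tau\ge2$ and $\gamma_0\log^{19}(k\tau)\le c$, then for $j=1,2,3$,*
$$1-C\gamma_0^{1/4}\log^{7/4}(k\tau)\;\le\;\frac{\langle p_j^2\rangle_\tau}{2D_{jj}\,\tau}\;\le\;1. \tag{18}$$

*(ii) On a torus of odd side $n\ge\max(3,k^4)$ with $\gamma_0\log^{19}N\le c$, with probability at least $1-N^{-3}$, every normalized Floquet state satisfies*
$$\max_a|\psi_a|^2\le\frac{C\log^{19}N}{N}.$$

## 5. Comparison with the self-consistent theory and with measurements

Fix any $A>1$, observe the system at time $\tau=\varepsilon^{-A}$, and let $\varepsilon\to0$. For $k\le c\varepsilon^{-1/2}$, Theorem 1 shows that the ratio $\langle p_1^2\rangle_\tau/(2D_{11}\tau)$ tends to 0. For $k\ge\varepsilon^{-1/2}\log^{10}(1/\varepsilon)$, Theorem 2 shows that it tends to 1. The change from localization to diffusion is thus confined to
$$c\,\varepsilon^{-1/2}\le k\le\varepsilon^{-1/2}\log^{10}(1/\varepsilon). \tag{19}$$

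The critical line predicted in [4], $k\propto\varepsilon^{-2/3}$, lies far outside this window. On that line the self-consistent theory gives $\langle p_1^2\rangle\simeq\Lambda_ct^{2/3}$, with $\Lambda_c\propto k^2$. But there $\gamma_0\le C\varepsilon^{2/9}$, and (18) gives
$$\langle p_1^2\rangle_\tau=(1+o(1))\,k^2\tau/2\qquad\text{for all }2\le\tau\le\exp(\varepsilon^{-1/100}).$$
Similarly, for $k=\varepsilon^{-b}$ with $1/2<b<2/3$, that theory predicts saturation at a value polynomial in $1/\varepsilon$. Theorem 2 rules this out.

The discrepancy comes from the cutoff $q_j^{\max}\propto D_{jj}^{-1/2}$ used in [4]. On the predicted line $D_{22}\propto\varepsilon^{2/3}$ tends to zero, so the transverse cutoff leaves the Brillouin zone. The lattice sum (6) is governed instead by $(D_{11}D_{22})^{-1/2}\asymp1/g$.

The seven measured thresholds in table 1 of [4] point the same way. As $\varepsilon$ goes from 0.2 to 0.8, they give values of $\varepsilon k_c^2$ between 1.88 and 2.34. The combination $\varepsilon^2(1+\varepsilon^2/4)^{1/2}k_c^3$, which is constant according to the simple analytic formula of [4], goes from about 1.2 to 3.3. This comparison is only indicative, because the experiment has deterministic phases, moderate anisotropy and at most 120 kicks.

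## 6. Conclusion

We have proved that the parameter $\varepsilon k^2$ controls the strongly anisotropic random-phase rotor. Small values give an insulator at all times. Logarithmically large values give classical diffusion and extended states on all polynomial scales. This replaces the exponent $2/3$ of [4] by $1/2$ on those scales, and establishes the law proposed in [5] up to logarithms.

Three questions remain open here. The phases are random, as in the theory of [4], and we make no claim for the deterministic phases of the experiment. The diffusive statement holds for $k\tau\le\exp(c\gamma_0^{-1/19})$, so it does not by itself give absolutely continuous spectrum; that would require a treatment of rare regions, as in [12]. Finally, we expect, but have not shown, that the logarithm in (19) can be removed.
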